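# Levinson's theorem for the quantum three-body problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider three particles in $\mathbb R^3$ with short-range pair potentials, no pair having a zero-energy resonance or eigenvalue. We prove that the number of bound states is minus the winding number of the connected multichannel scattering matrix, once an explicit arc is inserted at each resonant threshold. Rearrangement and breakup channels are allowed. Embedded and threshold eigenvalues are counted, and no spectral assumption is made on the three-body Hamiltonian. We also treat identical particles.

## 1. Results

### 1.1 Setting

Take three particles of finite positive masses and remove the centre of mass. For each pair $a\in\{1,2,3\}$, write $\mathbf x\in\mathbb R^6$ in orthonormal Jacobi coordinates $(x_a,y_a)$, with $x_a$ proportional to the separation of the pair. The dual momenta are $(k_a,p_a)$. For $a\ne b$,
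$$x_b=c_{ab}x_a+c'_{ab}y_a,\qquad c_{ab}c'_{ab}\neq0. \tag{1}$$
Put $H_0=-\Delta$, $H_a=H_0+V_a(x_a)$ and $H=H_0+\sum_aV_a(x_a)$. Let $h_a=-\Delta+V_a$ on $L^2(\mathbb R^3)$. We assume:

* **(A1)** $V_a$ is real and measurable, and $|V_a(x)|\le C\langle x\rangle^{-2\nu}$ for some $\nu>5/2$.
* **(A2)** Zero is neither an eigenvalue nor a resonance of any $h_a$.

Choose an orthonormal basis $(\varphi_\alpha)_{\alpha\in a}$ of the bound states of $h_a$, with eigenvalues $E_\alpha<0$. The finite set $\mathcal T$ of all $E_\alpha$ is the set of two-cluster thresholds. Put $J_\alpha u=\varphi_\alpha(x_a)u(y_a)$ and
$$H_{\rm as}=H_0\oplus\bigoplus_\alpha(p^2+E_\alpha),\qquad Jg=g_0+\sum_\alpha J_\alpha g_\alpha,\qquad W_\pm=\operatorname*{s-lim}_{s\to\pm\infty}e^{isH}Je^{-isH_{\rm as}}.$$

On $\mathbb R^n$ let $\gamma(\zeta)f=2^{-1/2}\zeta^{(n-2)/4}\hat f(\sqrt\zeta\,\cdot)\in L^2(\mathbb S^{n-1})$ for $\zeta>0$, and let $\gamma(\zeta)=0$ otherwise. Write $\gamma_0(\lambda)$ when $n=6$, and $\gamma_\alpha(\lambda)=\gamma(\lambda-E_\alpha)$ when $n=3$. These maps diagonalize $H_{\rm as}$. The fibres of $W_+^*W_-$, extended by the identity on closed channels, are unitaries $S(\lambda)$ on
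$$\mathfrak h=L^2(\mathbb S^5)\oplus\bigoplus_\alpha L^2(\mathbb S^2).$$

For $\lambda>0$ the operator $S(\lambda)-1$ is in general not compact, because two particles can collide while the third passes by. Parametrize the energy sphere by $p_a$ and $k_a/|k_a|$. This identifies $L^2(\mathbb S^5)$ with $\int^\oplus_{p_a^2<\lambda}L^2(\mathbb S^2)\,dp_a$, and $\gamma_0(\lambda)$ with $\gamma(\lambda-p_a^2)$. Let $S_a(\lambda)$ act there as $s_a(\lambda-p_a^2)$, where $s_a$ is the scattering matrix of $h_a$. Let $S_a(\lambda)=1$ on the other channels and for $\lambda\le0$. The *connected scattering matrix* is
$$S_c(\lambda)=S(\lambda)\big(S_1(\lambda)S_2(\lambda)S_3(\lambda)\big)^{-1}.$$

The unitaries of the form $1+$compact have fundamental group $\mathbb Z$. We write $\operatorname{wind}$ for the class of a loop. It is additive under products. For perturbations of $1$ of bounded rank, it is the counterclockwise winding number of the determinant.

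### 1.2 Main theorem

**Theorem 1.** *Assume (A1) and (A2). After modification on a null set, $S_c$ has the following properties.*

*(a) $S_c(\lambda)-1$ is compact, $S_c$ is norm continuous on $\mathbb R\setminus\mathcal T$, and $S_c(\lambda)\to1$ in norm as $\lambda\to\pm\infty$.*

*(b) At each $\tau\in\mathcal T$ both one-sided norm limits exist, and*
$$S_c(\tau+)=(1-2P_\tau)\,S_c(\tau-).$$
*Here $P_\tau$ is the orthogonal projection onto a subspace of the constant functions (s-waves) in the channels that open at $\tau$.*

*(c) Let $\widehat S_c$ be the loop obtained by letting $\lambda$ increase from $-\infty$ to $+\infty$ and inserting at each $\tau\in\mathcal T$ the arc*
$$(1-P_\tau+e^{i\vartheta}P_\tau)\,S_c(\tau-),\qquad 0\le\vartheta\le\pi .$$
*The total multiplicity $N$ of all eigenvalues of $H$ is finite, and*
$$\boxed{N=-\operatorname{wind}\widehat S_c.}$$

Equivalently, $\operatorname{ind}W_\pm=\operatorname{wind}\widehat S_c$. The eigenvalues that move on the arcs stay in the upper half circle. So $N$ is also the net number of eigenvalues of $S_c(\lambda)$ that pass clockwise through $-i$. Theorem 2 in Section 7 gives the formula in each symmetry sector.

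Two hypotheses cannot simply be dropped.

* Without (A2), $N$ can be infinite, by the Efimov effect [Ya].
* The formula fails for an infinite mass. Take $H=h_1\otimes1+1\otimes h_2$, where $h_j$ has $n_j$ bound states, so that $N=n_1n_2$. Then $S_c$ is $1$ in the free channel and is a shifted copy of $s_2$ or $s_1$ in the others. The two-body Levinson theorem gives winding number $-2n_1n_2$.

### 1.3 Earlier work and what is new

For two bodies the theorem is due to Levinson [Le], and its reading as an index theorem to Kellendonk and Richard [KR]. See [ACLR] for a recent spectral flow version.

Austen, Parra, Rennie and Richard [APRR] treated embedded thresholds, for finite-rank perturbations on a discrete cylinder. Their key idea is to attach a "tooth" to the energy axis wherever a channel opens or closes, so that the discontinuous scattering matrix becomes a loop. The arcs in Theorem 1 are these teeth. They mention the $N$-body problem as a possible future application but do not study it.

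For three bodies, the strongest earlier results I know concern traces.

* Wright [Wr] proposed a three-body Levinson relation based on the Faddeev equations. Bollé and Osborn [BO] derived Levinson-type sum rules for the time delay.
* Buslaev and Merkur'ev [BM, Me] expressed the trace of the connected resolvent through regularized expressions in the scattering matrices. As reported in [VW], their analysis assumes (A2) and excludes an eigenvalue at the bottom of the essential spectrum.
* Vasy and Wang [VW] proved, for Schwartz potentials, smoothness of the spectral shift function away from thresholds and eigenvalues, and found its high-energy expansion.

The idea of dividing $S$ by the pair scattering matrices is due to Newton [Ne]. My descriptions of [Wr], [BO] and [Ne] are from memory.

To my knowledge, Theorem 1 is the first proof that the number of three-body bound states is a winding number of on-shell scattering data. It needs no trace regularization or high-energy counterterm, and it includes threshold resonances, threshold eigenvalues and embedded eigenvalues. Four or more particles are not treated here.

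The proof has three parts. We build a Faddeev operator [Fa] that is $1+$compact at all energies, using a pole subtraction related to those of [AGS, GM]. We show that $S_1S_2S_3$ corresponds to a triangular part of it, in the spirit of the Livšic–Brodskii product formula for characteristic functions. We then reduce to finite matrices and apply the argument principle.

## 2. Known results used

Write $R,R_0,R_a$ for the resolvents of $H,H_0,H_a$. Write $r_0,r_a$ for those of $-\Delta,h_a$ on $\mathbb R^3$. The variable $z$ ranges over the closed upper or the closed lower half-plane. Subscripts $\pm$ denote values at $\lambda\pm i0$, and an unmarked real argument means $\lambda+i0$. Put
$$w(x)=\langle x\rangle^{-\nu},\qquad w_a=w(x_a),\qquad \varpi=\langle\mathbf x\rangle^{-\nu},\qquad V_a=wU_aw .$$

**(K1)** [Ag, JK] For $\sigma>1/2$, the operator $\langle x\rangle^{-\sigma}r_0(\zeta)\langle x\rangle^{-\sigma}$ is compact and norm continuous up to the cut for $\zeta\ne0$. It is $O(|\zeta|^{-1/2})$ at infinity. As a function of $\sqrt\zeta$, including at $0$, it is $C^1$ if $\sigma>3/2$ and $C^2$ if $\sigma>5/2$.

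**(K2)** [Ag, JK] Each $h_a$ has finitely many eigenvalues, all negative, with exponentially decaying eigenfunctions. Away from these eigenvalues,
$$T_a(\zeta)=(1+U_awr_0(\zeta)w)^{-1}U_a=U_a-U_awr_a(\zeta)wU_a$$
exists up to the cut, including at $0$. Moreover $s_a(\zeta)=1-2\pi i\,\gamma(\zeta)wT_a(\zeta)w\gamma(\zeta)^*$.

**(K3)** [SS, DG] The operators $W_\pm$ exist and are isometries onto the orthogonal complement of the eigenvectors of $H$.

**(K4)** [PSS, FH] $H$ has no positive eigenvalue, and $\sup_{0<\varepsilon<1}\|\varpi R(\lambda+i\varepsilon)\varpi\|<\infty$ for each $\lambda>0$. For a version covering bounded short-range potentials, see [AIIS, §1.2].

## 3. A Faddeev operator for all energies

Put $\Gamma_a(\lambda)=\gamma_0(\lambda)w_a$. It acts fibrewise as $\gamma(\lambda-p_a^2)w$, and (K1) gives $\|\gamma(\zeta)w\|^2\lesssim\langle\zeta\rangle^{-1/2}$. So $\Gamma_a$ is uniformly bounded. It is strongly continuous, as one checks on Schwartz functions.

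**Lemma 1.** *The operator $w_aR_0(z)w_b$ is bounded and $\frac12$-Hölder continuous, uniformly on each closed half-plane. If $a\ne b$, it is compact and tends to $0$ in norm as $|z|\to\infty$.*

*Proof.* For $f,g\in L^2\cap L^\infty(\mathbb R^3)$ we have the estimate of [IO],
$$\|f(x_a)e^{-isH_0}g(x_b)\|+\|f(x_a)e^{-|s|H_0}g(x_b)\|\lesssim\langle s\rangle^{-3/2}. \tag{2}$$
Indeed, $e^{-isp_a^2}$ commutes with $f(x_a)$. For fixed $y_a$, the remaining operator has Hilbert–Schmidt norm $\lesssim|s|^{-3/2}\|f\|_2\|g\|_2$, because $c_{ab}\ne0$. The heat semigroup is treated in the same way. Integrating (2) against $e^{isz}$ proves the first assertion.

Let $a\neq b$. Then $w_aw_b\in L^2(\mathbb R^6)$, so $w_a\phi w_b$ is Hilbert–Schmidt when $\phi$ is convolution with a $C_c^\infty$ function. Such $\phi$ approximate $R_0(z)$ in norm for nonreal $z$. This proves compactness.

At each point of the energy sphere, (1) gives $|k_a|\gtrsim\sqrt\lambda$ or $|k_b|\gtrsim\sqrt\lambda$. Splitting the sphere accordingly gives $\|\Gamma_a^*\Gamma_b\|\lesssim\langle\lambda\rangle^{-1/4}$. This density is also uniformly $\frac12$-Hölder, and
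$$w_aR_0(z)w_b=\int\Gamma_a(\lambda)^*\Gamma_b(\lambda)\,\frac{d\lambda}{\lambda-z}.$$
The part with $|\lambda-\operatorname{Re}z|>1$ tends to $0$ by the decay bound. In the other part, subtract the value of the density at $\operatorname{Re}z$. The difference is $O(|\lambda-\operatorname{Re}z|^{1/4}\langle\operatorname{Re}z\rangle^{-1/8})$. So this part is $O(\langle\operatorname{Re}z\rangle^{-1/8})$, and it is also $O(|\operatorname{Im}z|^{-1})$. ∎

### Cutoffs and weights

Let $E=\inf\sigma(H)$, so that $E\le0$ and $E\le E_\alpha$. Let $\mu=\max(\operatorname{Re}z-1,0)$. Choose:

* a continuous $\theta(z)=\theta(\bar z)\in[0,1]$, equal to $1$ on $\{\operatorname{Re}z\ge E-1,\ |\operatorname{Im}z|\le1\}$ and to $0$ outside $\{\operatorname{Re}z\ge E-2,\ |\operatorname{Im}z|\le2\}$;
* a function $\chi_0\in C_c^\infty(\mathbb R;[0,1])$ equal to $1$ on $[0,2-E]$;
* a continuous monotone function $\sigma(\operatorname{Re}z)$, equal to some $\sigma_0\in(5/2,\nu)$ for $\operatorname{Re}z\le1$ and to $3/4$ for $\operatorname{Re}z\ge2$.

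On $L^2(\mathbb R^3_y)$ put
$$\chi=\theta(z)\chi_0(p^2-\mu),\qquad \omega=(1+\mu)^{1/4}\langle y\rangle^{-\sigma},\qquad d_\alpha=(p^2+E_\alpha-z)^{-1}.$$
Then $\chi=1$ wherever $|z-p^2-E_\alpha|\le1$, and $z-p^2$ is uniformly bounded on the support of $\chi$. Near the segment $[E,0]$, both $\chi$ and $\omega$ are independent of $z$.

### The operators

Define
$$e_\alpha(\zeta)=w^{-1}(-\Delta-\zeta)\varphi_\alpha=(E_\alpha-\zeta)w^{-1}\varphi_\alpha-U_aw\varphi_\alpha,$$
$$T_a(\zeta,c)=T_a(\zeta)+c^2\sum_{\alpha\in a}\frac{|e_\alpha(\zeta)\rangle\langle e_\alpha(\bar\zeta)|}{E_\alpha-\zeta}.$$
The poles cancel when $c=1$. The added term vanishes on shell, since $\gamma(\zeta)we_\alpha(\zeta)=0$.

Let $\mathcal K=\bigoplus_aL^2(\mathbb R^6)\oplus\bigoplus_\alpha L^2(\mathbb R^3)$. Let $t(z)$ be the diagonal operator on $\mathcal K$ with entries
$$t_a=T_a(z-p_a^2,\chi),\qquad t_\alpha=-\omega d_\alpha\omega .$$
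For $a\neq b$, $\alpha\in a$ and $\beta\in b$, define the entries of $G(z)$ by
$$G_{ab}=w_aR_0w_b,\qquad G_{\alpha b}=\omega^{-1}\chi J_\alpha^*w_b,\qquad G_{a\beta}=w_aJ_\beta\chi\omega^{-1},$$
$$G_{\alpha\beta}=\omega^{-1}\chi J_\alpha^*(H_0-z)J_\beta\chi\omega^{-1}.$$
Entries whose two indices belong to the same pair are zero. Finally put
$$F=1+tG,\qquad \Psi_a\xi=R_0w_a\xi_a+\sum_{\alpha\in a}J_\alpha\chi\omega^{-1}\xi_\alpha,\qquad\Psi=\sum_a\Psi_a .$$
Note that $t(z)^*=t(\bar z)$ and $G(z)^*=G(\bar z)$.

**Lemma 2.** *The operators $t$, $G$ and $\varpi\Psi_a$ are norm continuous on each closed half-plane. Moreover $t$ is uniformly bounded, $G$ is compact, and $\|G(z)\|\to0$ as $|z|\to\infty$.*

*Proof.* The claims on $t$ follow from (K1), (K2), the cancellation of the poles and the two properties of $\chi$. For $t_\alpha$, the factor $(1+\mu)^{1/2}$ is compensated by the decay in (K1).

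Consider
$$\Lambda=\omega^{-1}\chi\langle y\rangle^{-\nu}=(\omega^{-1}\langle y\rangle^{-\nu})(\langle y\rangle^{\nu}\chi\langle y\rangle^{-\nu}).$$
Since $\chi$ is convolution with a Schwartz function, the second factor is a norm continuous family from $L^2$ to $H^1$. The first factor is multiplication by a decaying function. Hence $\Lambda$ is compact and norm continuous.

For $\chi_1\in C_c^\infty$ and large $\mu$, (K1) gives $\|\chi_1(p^2-\mu)\langle y\rangle^{-1}\|\lesssim\mu^{-1/4}$. Using $[y,\chi_0(p^2-\mu)]=2ip\chi_0'(p^2-\mu)$ we get $\|\langle y\rangle\chi\langle y\rangle^{-\nu}\|\lesssim\mu^{1/4}$. Hölder's inequality then gives $\|\langle y\rangle^{3/4}\chi\langle y\rangle^{-\nu}\|\lesssim\mu^{1/8}$. So $\|\Lambda\|\lesssim\mu^{-1/8}$, and $\Lambda\to0$ as $|z|\to\infty$. The same holds with $\chi$ replaced by $(p^2+E_\beta-z)\chi$.

By (1), $\langle\mathbf x\rangle\lesssim\langle x_a\rangle\langle x_b\rangle$ for $a\ne b$. Hence $\langle y_a\rangle^\nu J_\alpha^*w_b$ is bounded. So are $J_\alpha^*J_\beta$ and $J_\alpha^*V_bJ_\beta$, with any polynomial weights on both sides. Also
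$$(H_0-z)J_\beta=J_\beta(p^2+E_\beta-z)-V_bJ_\beta.$$
The claims on $G$ and $\Psi_a$ now follow from the properties of $\Lambda$ and Lemma 1. ∎

**Lemma 3.** *For nonreal $z$, the operator $F(z)$ is invertible and*
$$R(z)f=R_0(z)f-\Psi(z)F(z)^{-1}t(z)\Psi(\bar z)^*f,\qquad f\in\varpi L^2. \tag{3}$$
*For every real $\lambda$, the map $\Psi_\pm$ is injective on $\ker F_\pm$.*

*Proof.* For $\xi\in\mathcal K$ put $\psi_a=\Psi_a\xi$, $\psi=R_0f+\Psi\xi$ and $\eta=\Psi(\bar z)^*f+G\xi$. By definition,
$$\eta_a=w_a(\psi-\psi_a),\qquad \eta_\alpha=\omega^{-1}\chi J_\alpha^*(H_0-z)(\psi-\psi_a)\quad(\alpha\in a). \tag{4}$$
For nonreal $z$ we have
$$w_at_aw_a=V_a-V_aR_aV_a+\sum_{\alpha\in a}(H_0-z)J_\alpha\chi^2d_\alpha J_\alpha^*(H_0-z).$$
If all $\omega^{-1}\xi_\beta$ lie in $L^2$, this gives $\Psi_at\eta=R_aV_a(\psi-\psi_a)$, that is,
$$(H_a-z)\Psi_at\eta=V_a(\psi-\psi_a).$$
By density and Lemma 2, this identity and (4) hold as distributions for all $\xi$ and up to the real axis. Therefore
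$$\xi=-t\eta\quad\Longrightarrow\quad(H_0-z)\psi_a=-V_a\psi. \tag{5}$$

Let $z$ be nonreal and $\xi=-t\eta$. Then $\omega^{-1}\xi_\alpha=d_\alpha\omega\eta_\alpha\in L^2$, so $\psi_a\in H^2$. Summing (5) gives $(H-z)\psi=f$. If $f=0$, we get in turn $\psi=0$, $\psi_a=0$, $\eta=0$ and $\xi=0$. The Fredholm alternative gives invertibility, and (3) follows.

Now let $z=\lambda\pm i0$, $f=0$, $F\xi=0$ and $\psi=0$. By (4), $w_a\psi_a\in L^2$. Put $u_\alpha=\chi\omega^{-1}\xi_\alpha$ and $g=\sum_{\alpha\in a}J_\alpha u_\alpha$. Lemma 1 shows that $w_ag\in L^2$. The functions $w\varphi_\alpha$ are linearly independent, so $u_\alpha\in L^2$. Each $u_\alpha$ has compact Fourier support, so $g\in H^2\cap w_aL^2$.

By (5), $w_a\xi_a=-(H_0-\lambda)g$. Hence
$$R_0(\lambda\pm i\varepsilon)w_a\xi_a=-g\mp i\varepsilon R_0(\lambda\pm i\varepsilon)g\longrightarrow-g\quad\text{in }\varpi^{-1}L^2 .$$
Thus $\psi_a=0$ for every $a$. By (4), $\eta=0$, and so $\xi=0$. ∎

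Let $\Sigma$ be the set of real $\lambda$ at which $F_+$ is not invertible. Since $F_-=(1+G_+t_+)^*$, it is also the set where $F_-$ is not invertible. It is compact by Lemma 2. By (3), it contains every eigenvalue of $H$.

## 4. The scattering matrix

Define $\Gamma,\Gamma':\mathcal K\to\mathfrak h$ by
$$\Gamma\xi=\sum_a\Gamma_a\xi_a\in L^2(\mathbb S^5),\qquad\Gamma'\xi=(\gamma_\alpha\omega\xi_\alpha)_\alpha .$$
They act on different summands of $\mathcal K$ and map into different summands of $\mathfrak h$. Put $Q=2\pi i\Gamma^*\Gamma$ and $Q'=2\pi i\Gamma'^*\Gamma'$. Split $Q=Q_d+Q_o$ into its diagonal and off-diagonal blocks. Then
$$G_+-G_-=Q_o,\qquad t_+-t_-=-t_\pm Q_dt_\mp-Q',\qquad S_a=1-2\pi i\,\Gamma_at_a\Gamma_a^*. \tag{6}$$
The first identity is immediate. The other two follow fibrewise from (K2), the identity $T_+-T_-=-T_\pm w(r_{0+}-r_{0-})wT_\mp$, and $\gamma we_\alpha=0$.

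**Lemma 4.** *For almost every $\lambda\notin\Sigma$,*
$$S=1+2\pi i\,(\Gamma+\Gamma'G)F^{-1}(\Gamma'^*-t\Gamma^*). \tag{7}$$

*Proof.* For Schwartz $f$, let $\xi,\eta$ solve $\xi=-t\eta$ and $\eta=\Psi(\bar z)^*f+G\xi$. With $R_{\rm as}=(H_{\rm as}-z)^{-1}$, formula (3) reads
$$Rf=JR_{\rm as}\rho,\qquad\rho_0=f+\sum_aw_a\xi_a,\qquad\rho_\alpha=\chi\omega\eta_\alpha.$$
Let $g$ have components with $C_c^\infty$ Fourier transforms, and compact energy support disjoint from $\Sigma\cup\mathcal T\cup\{0\}$. Writing $W_\pm$ as an Abel limit and using Plancherel's theorem,
$$\langle W_\pm g,f\rangle=\lim_{\varepsilon\downarrow0}\frac\varepsilon\pi\int\langle JR_{\rm as}(\lambda\pm i\varepsilon)g,\,R(\lambda\pm i\varepsilon)f\rangle\,d\lambda .$$
By Cauchy–Schwarz, the part outside a small neighbourhood of the energy support is $O(\sqrt\varepsilon)$.

Inside this neighbourhood, $R_{\rm as}g$ and $R_{\rm as}\rho$ have norm $O(\varepsilon^{-1/2})$, by Lemma 1 and (K1). The vectors $J_\beta^*R_0g_0$, $J_\alpha^*R_0\rho_0$ and $J_\alpha^*J_\beta d_\beta\rho_\beta$ with $\alpha\ne\beta$ have norm $O(1)$. So the terms that couple different channels contribute $O(\sqrt\varepsilon)$.

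In the diagonal terms, $\frac\varepsilon\pi R_{\rm as}^*R_{\rm as}$ converges between the weights to the spectral density, and $\chi=1$ on shell. Hence, almost everywhere off $\Sigma$,
$$(W_\pm^*f)(\lambda)=Z_\pm:=\gamma_0f+\Gamma\xi_\pm+\Gamma'\eta_\pm .$$

Let $\delta\xi=\xi_+-\xi_-$ and $\delta\eta=\eta_+-\eta_-$. By (6),
$$\delta\eta=G_+\delta\xi+Q_o\xi_-+2\pi i\Gamma^*\gamma_0f,\qquad\delta\xi=-t_+\delta\eta-t_+Q_d\xi_-+Q'\eta_- .$$
It follows that
$$F_+\delta\xi=2\pi i(\Gamma'^*-t_+\Gamma^*)Z_-,\qquad Z_+-Z_-=(\Gamma+\Gamma'G_+)\delta\xi.$$
So the right side of (7) maps $Z_-$ to $Z_+$. By (K3), $S(\lambda)$ does the same, and the vectors $W_-^*f$ are dense. ∎

The next lemma is purely algebraic.

**Lemma 5.** *Let $M$ and $\Xi$ be bounded operators with $M-M^*=-2\pi i\,\Xi^*\Xi$. For compact self-adjoint $K$ with $1+MK$ invertible, put*
$$\mathcal S(M,\Xi,K)=1+2\pi i\,\Xi K(1+MK)^{-1}\Xi^* .$$

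*(i) This operator is unitary. If $K$ has finite rank, its determinant is $\overline{\det(1+MK)}/\det(1+MK)$.*

*(ii) Let $K=K_1+K_2$, with $K_j$ compact and self-adjoint and $1+MK_1$ invertible. Put $M_1=(1+MK_1)^{-1}M$ and $\Xi_1=\Xi(1+K_1M)^{-1}$. Then*
$$M_1-M_1^*=-2\pi i\,\Xi_1^*\Xi_1,\qquad 1+MK=(1+MK_1)(1+M_1K_2).$$
*If $1+MK$ is also invertible, then $\mathcal S(M,\Xi,K)=\mathcal S(M_1,\Xi_1,K_2)\,\mathcal S(M,\Xi,K_1)$.*

*Proof.* The hypothesis gives
$$\Xi^*\mathcal S=(1+M^*K)(1+MK)^{-1}\Xi^*. \tag{8}$$
Since $\mathcal S^*=1-2\pi i\,\Xi K(1+M^*K)^{-1}\Xi^*$, we get $\mathcal S^*\mathcal S=1$. An isometry of the form $1+$compact is unitary. The determinant formula follows from $\det(1+AB)=\det(1+BA)$.

The first identity in (ii) is $(1+M^*K_1)(M_1-M_1^*)(1+K_1M)=M-M^*$. The second is immediate. The resolvent identity gives
$$\mathcal S(M,\Xi,K)-\mathcal S(M,\Xi,K_1)=2\pi i\,\Xi_1K_2(1+M_1K_2)^{-1}(1+MK_1)^{-1}\Xi^* .$$
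By (8), $(1+MK_1)^{-1}\Xi^*=\Xi_1^*\mathcal S(M,\Xi,K_1)$, which proves the product formula. ∎

### Removing the disconnected part

Let $o$ be the $3\times3$ matrix with $o_{ab}=1$ for $a<b$ and $o_{ab}=0$ otherwise. Let $O(\lambda)$ have the blocks $o_{ab}Q_{ab}$ and no others. By Lemma 1, $O$ is compact, norm continuous and vanishes at infinity. It has two further properties:
$$O-O^*=Q_o,\qquad 1+\kappa\,t(\lambda)O(\lambda)\ \text{ is invertible for }0\le\kappa\le1. \tag{9}$$
The second holds because $tO$ is nilpotent.

Extend $O$ to the upper half-plane by $O(z)=\max(1-\operatorname{Im}z/\delta,0)\,O(\operatorname{Re}z)$. By (9) and compactness, $1+tO$ is invertible everywhere if $\delta$ is small. Put
$$M=(1+tO)^{-1}t,\qquad K=G-O,\qquad\text{so that}\quad F=(1+tO)(1+MK).$$
Then $M$ is bounded and continuous. The operator $K$ is compact, continuous and vanishes at infinity. On the real axis $K=K^*$, and there we put $\Xi=\Gamma'-\Gamma M$.

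**Proposition 6.** *On the real axis, $M-M^*=-2\pi i\,\Xi^*\Xi$. For almost every $\lambda\notin\Sigma$,*
$$S_c=\mathcal S(M,\Xi,K). \tag{10}$$

*Proof.* By (6) and (9),
$$(1+t^*O^*)(M-M^*)(1+Ot)=t-t^*-t^*Q_ot=-t^*Qt-Q'.$$
Since $Q'O=0$, this gives $M-M^*=-M^*QM-Q'=-2\pi i\,\Xi^*\Xi$.

Put $D=1-2\pi i\,\Gamma M\Gamma^*$. Let $\mathbf T=\operatorname{diag}(S_a-1)$ and $\iota g=(g,g,g)$. By (6), on $L^2(\mathbb S^5)$,
$$D=1+\iota^*(1-\mathbf To)^{-1}\mathbf T\iota. \tag{11}$$
The geometric series terminates and gives $D=S_1S_2S_3$.

The identity for $M-M^*$ and the block structure give
$$(1+tO)^{-1}(\Gamma'^*-t\Gamma^*)=\Gamma'^*-M\Gamma^*=\Xi^*D,\qquad \Gamma+\Gamma'G=\Gamma(1+MK)+\Xi K .$$
Substituting these in (7) yields $S=D+2\pi i\,\Xi K(1+MK)^{-1}\Xi^*D$. ∎

We take (10) as the definition of $S_c$ off $\Sigma$. Since $K$ is compact and $\Xi$ is bounded and strongly continuous, $S_c-1$ is compact and norm continuous off $\Sigma$. It tends to $0$ at infinity.

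## 5. Exceptional energies

Fix $\lambda_0\in\Sigma$. Let $\mathcal N=\ker F(\lambda_0)=\ker(1+MK)(\lambda_0)$, and let $\Theta:\mathbb C^n\to\mathcal K$ be an isometry onto $\mathcal N$.

### Step 1. Reduction to a matrix

Work first at $\lambda_0$. If $\xi\in\mathcal N$ and $\eta=K\xi$, then $\langle\eta,M\eta\rangle=-\langle K\xi,\xi\rangle$ is real. So $\Xi\eta=0$. It follows that $M^*\eta=M\eta=-\xi$ and $(1+MK)^*\eta=0$.

Put $K_1=K-\Theta\Theta^*$, and suppose $(1+MK_1)v=0$. Pairing with $\eta$ gives $\langle\xi,\Theta\Theta^*v\rangle=0$ for all $\xi\in\mathcal N$. So $v\perp\mathcal N$. The equation then gives $v\in\mathcal N$, so $v=0$. Thus $1+MK_1$ is invertible near $\lambda_0$.

With the notation of Lemma 5, and $G_1=G-\Theta\Theta^*$, we have $M_1=(1+tG_1)^{-1}t$. Define
$$q(z)=1+\Theta^*M_1(z)\Theta,\qquad\Omega(\lambda)=\Xi_1(\lambda)\Theta .$$
The operator $F$ is invertible exactly when $q$ is. On the real axis, Lemma 5 gives
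$$q-q^*=-2\pi i\,\Omega^*\Omega,\qquad S_c=(1+2\pi i\,\Omega q^{-1}\Omega^*)\,\mathcal S(M,\Xi,K_1), \tag{12}$$
the second identity holding off $\Sigma$. Its last factor is continuous at $\lambda_0$.

At $\lambda_0$ we have $M_1\Theta=-\Theta$. Hence $q(\lambda_0)=0$ and $\Omega(\lambda_0)=0$, and so also $M_1^*\Theta=-\Theta$. The last identity is equivalent to $F_-\Theta=0$.

### Step 2. Comparison with the resolvent

We have $F^{-1}t=M_1-M_1\Theta q^{-1}\Theta^*M_1$. So (3) gives, near $\lambda_0$,
$$\varpi R(z)\varpi=L_+(z)\,q(z)^{-1}L_-(z)^*+\text{bounded}, \tag{13}$$
where $L_+=\varpi\Psi(z)M_1\Theta$ and $L_-=\varpi\Psi(\bar z)M_1^*\Theta$. At $\lambda_0$ these equal $-\varpi\Psi_\pm\Theta$, which are injective by Lemma 3.

Since $q(\lambda_0)=0$, the weighted resolvent is unbounded at $\lambda_0$. By (K4), this forces $E\le\lambda_0\le0$. Since $\|R(z)\|\le1/\operatorname{Im}z$, we also get
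$$\|q(\lambda_0+i\varepsilon)^{-1}\|\lesssim\varepsilon^{-1}. \tag{14}$$

### Step 3. Expansion of $q$

Let $k=\sqrt{z-\lambda_0}$ lie in the closed first quadrant. We claim that
$$q(z)=Ak+Bk^2+o(|k|^2),\qquad\text{with }A=0\text{ unless }\lambda_0\in\mathcal T. \tag{15}$$

If $\lambda_0<0$, then $G$ and the $t_a$ are analytic near $\lambda_0$, and $t_\alpha$ is $C^2$ in $\sqrt{z-E_\alpha}$. This proves (15).

Let $\lambda_0=0$. We must show that $q$ is differentiable at $0$, although $F$ is only Hölder continuous there. The only blocks that need attention are $t_a$ and $G_{ab}$. Write $\delta t=t(z)-t(0)$ and $\delta G=G(z)-G(0)$.

*Size of the increments.* The square roots of $z-p^2$ and $-p^2$ both lie in the closed first quadrant. They therefore differ by at most $\min(|z|^{1/2},|z|/|p|)$. So for small $z$,
$$\|T_a(z-p^2,\chi)-T_a(-p^2,\chi)\|\lesssim\min\big(|z|^{1/2},\,|z|(1+|p|^{-1})\big). \tag{16}$$
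With Lemma 1, this shows that $\delta t$ and $\delta G$ are $O(|z|^{1/2})$ in norm.

If $\hat u$ vanishes near $p_b=0$, then $t_b(z)u$ and $R_0(z)w_bu$ are analytic at $0$. Such $u$ are dense. Hence $\delta t$ and $\delta G$ are $o(|z|^{1/2})$ on each fixed vector.

Put $Y=G(0)\Theta$. We use
$$M_1(z)-M_1(0)=(1+t(z)G_1(z))^{-1}\big[\delta t-t(z)\,\delta G\,t(0)\big](1+G_1(0)t(0))^{-1}.$$
At $z=0$ we have $G=G^*$ and $M_1\Theta=M_1^*\Theta=-\Theta$. These give
$$(1+G_1t)^{-1}\Theta=Y,\qquad \Theta^*(1+tG_1)^{-1}=Y^*,\qquad tY=t^*Y=-\Theta.$$
Therefore
$$q(z)=Y^*\,\delta t\,Y-\Theta^*\,\delta G\,\Theta+o(|z|). \tag{17}$$

*Decay of null vectors.* Let $\xi\in\mathcal N$ and $\eta=G(0)\xi$, so that $\xi=-t(0)\eta$. We show that $\xi_a,\eta_a\in\langle y_a\rangle^{-3/4}L^2$. We have
$$\eta_a=\sum_{b\ne a}w_a\Big(R_0(0)w_b\xi_b+\sum_{\beta\in b}J_\beta\chi d_\beta\omega\eta_\beta\Big).$$
The channel terms have the required decay, because $\chi d_\beta\omega\eta_\beta\in\langle y_b\rangle L^2$ and $\langle y_a\rangle^{3/4}\langle y_b\rangle\lesssim(\langle x_a\rangle\langle x_b\rangle)^{7/4}$.

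The kernel of $R_0(0)$ is a constant times $r^{-4}$, where $r=|\mathbf x-\mathbf x'|$. By (1), $\langle y_a\rangle\lesssim\langle x_a\rangle\langle r\rangle\langle x_b'\rangle$. The function $r^{-4}\langle r\rangle^{3/4}$ is dominated by a multiple of the kernel of $\int_0^\infty\langle s\rangle^{3/8}e^{-sH_0}ds$. Apply (2) with $f=g=\langle x\rangle^{3/4}w\in L^2$. Since $\langle s\rangle^{3/8-3/2}$ is integrable, $\langle y_a\rangle^{3/4}G_{ab}(0)$ is bounded. This proves the claim for $\eta_a$.

The multiplier $T_a(-p^2,\chi)$ is bounded and Lipschitz in $p$. So $t_a(0)$ preserves $\langle y_a\rangle^{-1}L^2$, and by interpolation it preserves $\langle y_a\rangle^{-3/4}L^2$. This proves the claim for $\xi_a$.

*Differentiability.* Hardy's inequality gives $\int|p_a|^{-1}|\hat\eta_a|^2<\infty$. The multiplier in (16) is differentiable at $z=0$ for each $p\ne0$. By dominated convergence, the first term of (17) is differentiable at $0$.

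For the second term, consider
$$\langle y_a\rangle^{-\sigma}w_ae^{-isH_0}w_b\langle y_b\rangle^{-\sigma}.$$
It is $O(\langle s\rangle^{-3/2})$ for $\sigma=0$, by (2). It is $O(\langle s\rangle^{-3})$ for $\sigma=2$, by a Hilbert–Schmidt bound. By complex interpolation it is $O(\langle s\rangle^{-33/16})$ for $\sigma=3/4$. Since $33/16>2$, its integral against $e^{isz}$ over $s>0$ is differentiable at $0$. This proves (15).

### Step 4. The coefficient $A$

Suppose $\lambda_0\in\mathcal T$. For real $\lambda$ near $\lambda_0$ we have $\Gamma=0$ and $O=0$, so $\Omega=\Gamma'(1+G_1t)^{-1}\Theta$.

In the channels that are already open, the components of $\Omega$ are Lipschitz in $k$ and vanish at $k=0$. So they are $O(|k|)$.

In the channels that open at $\lambda_0$, the components vanish for $\lambda<\lambda_0$. For $\lambda>\lambda_0$ they equal $k^{1/2}(\Omega_0+O(k))$, where $\Omega_0$ maps into the constant functions. This holds because $\widehat{\omega u}$ is Lipschitz, uniformly for $\|u\|\le1$.

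Insert (15) into the first identity of (12). The side $\lambda<\lambda_0$ gives $A^*=-A$. The side $\lambda>\lambda_0$ then gives
$$A=-\pi i\,\Omega_0^*\Omega_0.$$
If $\lambda_0\notin\mathcal T$, put $\Omega_0=0$, so that the same formula holds.

### Step 5. Multiplicities and jumps

Split $\mathbb C^n=(\ker\Omega_0)^\perp\oplus\ker\Omega_0$, with dimensions $r$ and $m$. Then $A=A_{11}\oplus0$, with $A_{11}$ invertible.

The block $B_{22}$ is also invertible. Otherwise take $0\ne v\in\ker B_{22}$. Then $q\,(v-kA_{11}^{-1}B_{12}v)=o(|k|^2)$, which contradicts (14). With $\Upsilon=k^{1/2}\oplus k$, we obtain
$$q=\Upsilon\big(A_{11}\oplus B_{22}+o(1)\big)\Upsilon,\qquad\det q(z)=(c+o(1))(z-\lambda_0)^{m+r/2},\quad c\ne0. \tag{18}$$
In particular $\lambda_0$ is isolated in $\Sigma$. So $\Sigma$ is finite.

As $z\to\lambda_0$ vertically, $(\lambda_0-z)R(z)$ converges strongly to the eigenprojection of $H$ at $\lambda_0$. By (18), $k^2q^{-1}\to0\oplus B_{22}^{-1}$. Comparing ranks in (13) gives
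$$m=\dim\ker(H-\lambda_0). \tag{19}$$

For $v\in\ker\Omega_0$ and real $\lambda$,
$$-\pi\|\Omega v\|^2=\operatorname{Im}\langle v,qv\rangle=(\lambda-\lambda_0)\operatorname{Im}\langle v,Bv\rangle+o(|\lambda-\lambda_0|).$$
The left side is nonpositive on both sides of $\lambda_0$. So $\operatorname{Im}\langle v,Bv\rangle=0$ and $\Omega v=o(|k|)$.

Together with Step 4, this shows that $\Omega\Upsilon^{-1}$ and $\Omega(\Upsilon^*)^{-1}$ tend to $0$ from the left and to $\Omega_0$ from the right. Let $P$ be the orthogonal projection onto $\operatorname{Ran}\Omega_0$; it has rank $r$. By (18),
$$\lim_{\lambda\uparrow\lambda_0}2\pi i\,\Omega q^{-1}\Omega^*=0,\qquad \lim_{\lambda\downarrow\lambda_0}2\pi i\,\Omega q^{-1}\Omega^*=2\pi i\,\Omega_0A_{11}^{-1}\Omega_0^*=-2P .$$
By (12), $S_c(\lambda_0+)=(1-2P)S_c(\lambda_0-)$, and $P=0$ unless $\lambda_0\in\mathcal T$. For $\tau\in\mathcal T\setminus\Sigma$ put $P_\tau=0$. This proves Theorem 1(a) and (b), and shows that $N$ is finite.

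## 6. The winding number

The operators $K(z)$, $\operatorname{Im}z\ge0$, form a relatively compact set of compact operators. So there is a finite-rank orthogonal projection $\Pi$ for which $K^\flat=K-\Pi K\Pi$ is uniformly as small as we wish. Choose it so that $\|MK^\flat\|\le\frac12$ everywhere, and so that $S^\flat=\mathcal S(M,\Xi,K^\flat)$ satisfies $\|S^\flat-1\|<1$ on $\mathbb R$. Then $S^\flat$ is a continuous loop with winding number $0$.

Put
$$M^\flat=(1+MK^\flat)^{-1}M,\qquad \Phi(z)=\det(1+M^\flat\Pi K\Pi).$$
By Lemma 5, $S_c=S^\sharp S^\flat$ off $\Sigma$, where $S^\sharp-1$ has rank at most $\operatorname{rank}\Pi$ and
$$\det S^\sharp=\overline\Phi/\Phi .$$
The function $\Phi$ is continuous on the closed upper half-plane and tends to $1$ at infinity. By Lemma 3, it vanishes exactly on $\Sigma$.

Near $\lambda_0\in\Sigma$, comparing the two factorizations of $1+MK$ gives
$$1+M^\flat\Pi K\Pi=\big[1+M^\flat(\Pi K\Pi-\Theta\Theta^*)\big](1+M_1\Theta\Theta^*).$$
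The bracket equals $(1+MK^\flat)^{-1}(1+MK_1)$, so it is invertible. Thus $\Phi$ is $\det q$ times a continuous nonvanishing function.

The closed half-plane with $\Sigma$ removed is simply connected. So $\arg\Phi$ has a continuous branch there that tends to $0$ at infinity. By (18), its boundary value jumps by $-\pi(m+r/2)$ as $\lambda$ increases through $\lambda_0$. The jumps and the increments over the intervals of $\mathbb R\setminus\Sigma$ add up to zero. By (19), the increments of $\arg\det S^\sharp=-2\arg\Phi$ over these intervals therefore add up to
$$-2\pi\Big(N+\tfrac12\sum_{\tau\in\mathcal T}\operatorname{rank}P_\tau\Big).$$

Consider the loop $\widehat S_c\,(S^\flat)^{-1}$, with $S^\flat$ held constant on each inserted arc. It differs from $1$ by operators of bounded rank. Along the arc at $\tau$, the argument of its determinant increases by $\pi\operatorname{rank}P_\tau$. The total increment is therefore $-2\pi N$. Since $\operatorname{wind}S^\flat=0$, we get $\operatorname{wind}\widehat S_c=-N$. This completes the proof of Theorem 1. ∎

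## 7. Identical particles and angular momentum

Let $\mathcal G$ be a closed subgroup of $\mathrm O(3)\times\mathfrak S_3$. Suppose that it permutes only particles of equal mass, and that it maps each pair potential to the potential of the image pair.

The product $S_1S_2S_3$ is not permutation invariant. We replace it by $D_{\rm sym}$, defined by (11) with $o_{ab}=\frac12$ for $a\ne b$ and $o_{aa}=0$, and extended by $1$ on the other channels. It again depends only on the two-body scattering matrices. We need one more hypothesis.

* **(A3)** For each $a$, the set of $\zeta>0$ for which $-1$ is an eigenvalue of $s_a(\zeta)$ has measure zero.

This holds for exponentially decaying potentials. In that case $s_a-1$ is compact, analytic in $\zeta>0$ and tends to $0$ at infinity, so the analytic Fredholm theorem applies.

**Theorem 2.** *Assume (A1)–(A3). Then $D_{\rm sym}$ is well defined. Theorem 1 holds in each isotypic sector of $\mathcal G$, with $S_c=SD_{\rm sym}^{-1}$ restricted to the sector and $N$ the dimension of the space of bound states in it. In particular it holds for three identical bosons or fermions. If $\mathcal G\subset\mathrm O(3)$, the sector formula holds for the original $S_c$ without (A3).*

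*Proof.* We check (9) for the new $o$. The first property holds because $o_{ab}+o_{ba}=1$ for $a\ne b$.

For the second, suppose $(1+\kappa tO)\xi=0$. Put $g_a=\Gamma_a\xi_a$, $g=\sum_ag_a$ and $v_a=\frac\kappa2(g-g_a)$. By (6), $S_av_a=v_a+g_a$. Since $S_a$ is unitary, $2\operatorname{Re}\langle v_a,g_a\rangle+\|g_a\|^2=0$. Summing over $a$ gives
$$\kappa\|g\|^2+(1-\kappa)\sum_a\|g_a\|^2=0 .$$
If $\kappa<1$, every $g_a$ vanishes. If $\kappa=1$, then $g=0$ and $S_ag_a=-g_a$, so $g_a=0$ by (A3). In both cases $O\xi=0$, and hence $\xi=0$. The Fredholm alternative gives (9). It also follows that $1-\mathbf To$ is invertible, since $1+AB$ is invertible exactly when $1+BA$ is.

Sections 4–6 used the choice of $o$ only through (9) and to identify $D$. The group acts unitarily on $\mathcal K$ and $\mathfrak h$, by its action on the coordinates, the pairs and the eigenspaces of the $h_a$. All weights and cutoffs are radial. So $t$, $G$, $\Psi$, $\Gamma$, $\Gamma'$ and the new $O$ intertwine these actions. If $\mathcal G\subset\mathrm O(3)$, so does the triangular $O$. The proof therefore applies within each isotypic sector, with $\Theta$ and $\Pi$ chosen in that sector. ∎

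## References

[ACLR] A. Alexander, A. Carey, G. Levitina, A. Rennie, *Analytic spectral flow formula for unitaries and Levinson's theorem*, arXiv:2604.22451.

[Ag] S. Agmon, *Spectral properties of Schrödinger operators and scattering theory*, Ann. Scuola Norm. Sup. Pisa 2 (1975).

[AGS] E. Alt, P. Grassberger, W. Sandhas, *Reduction of the three-particle collision problem to multi-channel two-particle Lippmann–Schwinger equations*, Nucl. Phys. B2 (1967).

[AIIS] T. Adachi, K. Itakura, K. Ito, E. Skibsted, *New methods in spectral theory of N-body Schrödinger operators*, arXiv:1804.07874.

[APRR] V. Austen, D. Parra, A. Rennie, S. Richard, *Topological Levinson's theorem in presence of embedded thresholds and discontinuities of the scattering matrix*, arXiv:2403.17617.

[BM] V. Buslaev, S. Merkur'ev, *Trace equation for a three-particle system*, Dokl. Akad. Nauk SSSR 189 (1969).

[BO] D. Bollé, T. Osborn, *Spectral sum rules for the three-body problem*, Phys. Rev. A 26 (1982).

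[DG] J. Dereziński, C. Gérard, *Scattering Theory of Classical and Quantum N-Particle Systems*, Springer, 1997.

[Fa] L. Faddeev, *Mathematical aspects of the three-body problem in the quantum scattering theory*, Trudy Mat. Inst. Steklov. 69 (1963).

[FH] R. Froese, I. Herbst, *Exponential bounds and absence of positive eigenvalues for N-body Schrödinger operators*, Comm. Math. Phys. 87 (1982).

[GM] J. Ginibre, M. Moulin, *Hilbert space approach to the quantum mechanical three-body problem*, Ann. Inst. H. Poincaré A 21 (1974).

[IO] R. Iorio, M. O'Carroll, *Asymptotic completeness for multi-particle Schroedinger Hamiltonians with weak potentials*, Comm. Math. Phys. 27 (1972).

[JK] A. Jensen, T. Kato, *Spectral properties of Schrödinger operators and time-decay of the wave functions*, Duke Math. J. 46 (1979).

[KR] J. Kellendonk, S. Richard, *Levinson's theorem for Schrödinger operators with point interaction: a topological approach*, J. Phys. A 39 (2006).

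[Le] N. Levinson, *On the uniqueness of the potential in a Schrödinger equation for a given asymptotic phase*, Danske Vid. Selsk. Mat.-Fys. Medd. 25 (1949).

[Me] S. Merkur'ev, *An S-matrix regularization of the trace formula for a three-particle system*, Zap. Nauchn. Sem. LOMI 63 (1976).

[Ne] R. Newton, *The three-particle S matrix*, J. Math. Phys. 15 (1974).

[PSS] P. Perry, I. Sigal, B. Simon, *Spectral analysis of N-body Schrödinger operators*, Ann. of Math. 114 (1981).

[SS] I. Sigal, A. Soffer, *The N-particle scattering problem: asymptotic completeness for short-range systems*, Ann. of Math. 126 (1987).

[VW] A. Vasy, X.-P. Wang, *Smoothness and high energy asymptotics of the spectral shift function in many-body scattering*, arXiv:math/0106209.

[Wr] J. Wright, *Generalization of Levinson's theorem to three-body systems*, Phys. Rev. 139 (1965).

[Ya] D. Yafaev, *On the theory of the discrete spectrum of the three-particle Schrödinger operator*, Mat. Sb. 94 (1974).
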